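\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sch}{\mathcal S}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title[Dense Data with Global Smooth Solutions]{Global Smooth Solutions of the Boltzmann Equation without Angular Cut-off for an $L^1$-Dense Set of Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the initial data which generate global smooth solutions of the non cut-off Boltzmann equation on $\T^3\times\R^3$ are dense among all nonnegative integrable functions. The result covers every inverse-power potential $r^{-(p-1)}$ with $p>3$. More precisely, every smooth, rapidly decaying datum, whatever its size, becomes globally regular when an arbitrarily small mass of sufficiently fast particles is added to it. The solution is unique, conserves energy, and converges to a Maxwellian. The perturbation is small in every unweighted Sobolev norm, but its energy is large, and the regularity problem for a prescribed datum is not settled here. The main estimate is a pointwise bound which is uniform as the data concentrate to a Dirac mass in velocity.
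\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main theorem, and historical background}

The Cauchy problem for Boltzmann's equation has two kinds of global theory. The first gives unique, regular solutions near special states. It began in 1974 with Ukai's theorem near equilibrium \cite{U}, and was extended to data near vacuum by Illner and Shinbrot \cite{IlS} in 1984. The second, due to DiPerna and Lions \cite{DL} in 1989, allows general data but gives only renormalized solutions. Both were first developed under an angular cut-off. For long-range interactions, Alexandre and Villani \cite{AV} constructed renormalized solutions with a defect measure in 2002. Unique global solutions near equilibrium were then obtained by Gressman and Strain \cite{GS0,GS}, and by Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY}.

Whether every smooth datum has a global smooth solution remains unknown for the physical kernels. We consider a weaker question: can every datum be approximated by data which do? We show that it can, in the topology of $L^1$. The mechanism is the fractional diffusion produced by grazing collisions.

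The equation is
\begin{equation}\label{boltz}
\partial_tF+v\cdot\nabla_xF=\Q(F,F),\qquad x\in\T^3=\R^3/\mathbb Z^3,\quad v\in\R^3,
\end{equation}
with the collision operator
\[
\Q(f,g)(v)=\int_{\R^3}dv_*\int_{\mathbb S^2}d\sigma\,B(|v-v_*|,\cos\theta)\,\big[f(v_*')g(v')-f(v_*)g(v)\big].
\]
Here $\theta$ is the angle between $v-v_*$ and $\sigma$, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]

\subsection{The kernel and the main theorem}
We take $B=|v-v_*|^\gamma b(\cos\theta)$ and make two assumptions.
\begin{itemize}
\item After the usual symmetrization, $b$ vanishes for $\theta>\pi/2$, and for some $c_b>0$ and $s\in(0,1)$,
\begin{equation}\label{angular}
c_b\,\theta^{-1-2s}\le \sin\theta\;b(\cos\theta)\le c_b^{-1}\theta^{-1-2s},\qquad 0<\theta\le\pi/2 .
\end{equation}
\item The exponents satisfy
\begin{equation}\label{range}
\gamma<1,\qquad 0<\nu:=\gamma+2s\le2 .
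\end{equation}
\end{itemize}
The potential $r^{-(p-1)}$ gives $\gamma=\frac{p-5}{p-1}$ and $s=\frac1{p-1}$, so both assumptions hold for all $p>3$.

Write $\ang v=(1+|v|^2)^{1/2}$. Let $\Sch$ be the space of smooth functions of $(x,v)$, periodic in $x$, all of whose derivatives decay faster than any power of $\ang v$. A \emph{smooth solution} on a time interval $I$ is a nonnegative solution in $C^\infty(I;\Sch)$.

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{angular} and \eqref{range}. Let $H\ge0$ be a smooth function supported in the unit ball of $\R^3$, with $H(0)>0$. For every nonnegative $F_0\in\Sch$ there is $\lambda_0\ge1$ such that, for all $\lambda\ge\lambda_0$, equation \eqref{boltz} has a unique smooth solution on $[0,\infty)$ with
\begin{equation}\label{datum}
F(0,x,v)=F_0(x,v)+\lambda^{-3}H(v/\lambda).
\end{equation}
This solution conserves mass, momentum and energy, and is bounded in $\Sch$ uniformly in time. It converges in $\Sch$ to the corresponding Maxwellian faster than any power of $1/t$.

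The threshold $\lambda_0$ depends only on the kernel, on $H$, and on upper bounds for the numbers $N_r=\sup_{x,v}\ang v^rF_0$, $r\ge0$.
\end{theorem}

The added mass $\int H\,dv$ may be as small as we please. The datum $F_0$ may have any amplitude and may contain vacuum. Its derivatives do not affect $\lambda_0$.

\begin{corollary}\label{dense}
Let $\mathcal G\subset\Sch$ be the set of data whose solutions have the properties listed in Theorem \ref{main}. Every nonnegative $F_0\in\Sch$ is the limit of a sequence $F_n\in\mathcal G$, in the sense that
\[
\big\|\ang v^k\partial_{x,v}^\alpha(F_n-F_0)\big\|_{L^p(\T^3\times\R^3)}\to0
\]
for all $\alpha$, all $1\le p\le\infty$ and all $0\le k\le3-3/p$. In particular $\mathcal G$ is dense in the nonnegative cone of $L^1(\T^3\times\R^3)$.
\end{corollary}

Thus a finite-time singularity, if one exists for these kernels, can be removed by a spatially homogeneous perturbation that is small in all of these norms.

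\subsection{Review of the theory of smooth solutions}
Since \cite{GS,AMUXY}, the theory near equilibrium has been extended to rougher data and to polynomial tails; see \cite{DLSS,SS,HST2}. Chaturvedi \cite{C} proved the stability of vacuum in the whole space for moderately soft potentials. Data near a spatially homogeneous solution were treated with cut-off by Arkeryd, Esposito and Pulvirenti \cite{AEP} and by Gualdani, Mischler and Mouhot \cite{GMM}. Without cut-off, He and Jiang \cite{HJ} proved for $\gamma\ge0$ that uniformly smooth global solutions are stable. Theirs is an openness statement in a strong topology, while Corollary \ref{dense} is a density statement in a weaker one. These works on weakly inhomogeneous data are the closest in spirit to ours. We know of no earlier density theorem of this kind.

For general data, Imbert and Silvestre \cite{IS} showed that pointwise bounds on the mass, energy and entropy densities imply bounds in $\Sch$. Singularities have recently been constructed for very hard potentials, outside the physical range \cite{BCGJVY,JSWZZ,VH}. Golding, Henderson and Silvestre \cite{GHS} showed that the Euler implosions behind those constructions cannot serve the same purpose when $\gamma<\sqrt3$.

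Our proof borrows three ideas. Comparison with barriers, after writing $\Q$ as an integro-differential operator, is due to Silvestre \cite{S} and to Imbert, Mouhot and Silvestre \cite{IMS}. The use of \cite{IS} inside a continuity argument follows Silvestre and Snelson \cite{SS}. Freezing the coefficients of a jump operator at the pole of its heat kernel is the first step of Levi's method; see Chen and Zhang \cite{CZ}. The new point is that this heat kernel gives a barrier for the nonlinear equation, with bounded mass over an unbounded range of velocity scales.

\subsection{Limitations, and open problems}
The perturbation in \eqref{datum} has energy proportional to $\lambda^2$, and this is essential to the proof. It heats the gas until the mean free path is much longer than the period. The perturbed solution therefore does not stay close to the solution with datum $F_0$. We do not prove global regularity for $F_0$ itself, nor density in the energy norm. We also have no explicit bound for $\lambda_0$.

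The two strict inequalities in \eqref{range} are natural for this mechanism. Heating lengthens the mean free path only if $\gamma<1$. The diffusion caused by the fast particles, of strength $\lambda^{\gamma+2s}$, is large only if $\gamma+2s>0$.

\section{Notation, rescaling, the main estimates, and the plan of the proof}

We write $X\lesssim Y$ for $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. Constants may depend on the kernel, on $H$, and on parameters that have already been fixed. They never depend on $\lambda$, on the time, or on the period. The ball of radius $R$ about the origin is $B_R$, and $m=\int H\,dv$.

\subsection{Reformulation}
Set $t_0=\lambda^{-2s}$ and
\begin{equation}\label{scaling}
f(t,x,v)=\lambda^3F\big(\lambda^{-\gamma}(t-t_0),\,\lambda^{1-\gamma}x,\,\lambda v\big),\qquad t\ge t_0 .
\end{equation}
Each term of \eqref{boltz} is multiplied by $\lambda^{3-\gamma}$, so $f$ solves the same equation. Its period in $x$ is $L=\lambda^{\gamma-1}$, and
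\begin{equation}\label{scaleddatum}
f(t_0,x,v)=H(v)+\lambda^3F_0(x/L,\lambda v).
\end{equation}
As $\lambda\to\infty$ the period shrinks to zero, but the second term concentrates at $v=0$.

Put $\delta_hg(v)=g(v+h)+g(v-h)-2g(v)$. As recalled in the Appendix,
\begin{equation}\label{split}
\Q(f,g)=\mathcal L_fg+c_0\,(f*|\cdot|^\gamma)\,g,\qquad
\mathcal L_fg(v)=\frac12\int_{\R^3}dh\,\delta_hg(v)\,K_f(v,h),
\end{equation}
where $c_0>0$ and
\begin{equation}\label{kernel}
K_f(v,h)=|h|^{-3-2s}\int_{z\perp h,\ |z|\ge|h|}dz\,f(v+z)\,|z|^{\nu+1}\,\omega(|h|/|z|).
\end{equation}
Here $\omega\approx1$ on $(0,1]$, and $dz$ is area measure on the plane. The kernel is even in $h$, linear in $f$, and nonnegative when $f\ge0$. Consequently
\begin{equation}\label{touch}
0\le f\le g,\quad f(v)=g(v)\qquad\Longrightarrow\qquad\Q(f,f)(v)\le\Q(f,g)(v).
\end{equation}

Choose $h_0>0$ such that $H\ge H(0)/2$ on $B_{2h_0}$. Define
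\[
j(h)=\begin{cases}K_H(0,h),&|h|\le h_0,\\ |h|^{-3-2s},&|h|>h_0,\end{cases}
\qquad\mathcal Jg(v)=\frac12\int_{\R^3}dh\,\delta_hg(v)\,j(h).
\]
Then $j$ is even and $j(h)\approx|h|^{-3-2s}$. Let $p_t$ be the heat kernel of $\mathcal J$. It is a probability density, smooth for $t>0$, and $\partial_tp_t=\mathcal Jp_t$. With the abbreviations
\[
w=t^{1/(2s)},\qquad D=w+|v|,
\]
it satisfies
\begin{equation}\label{heat}
p_t(v)\approx t\,D^{-3-2s},\qquad|\nabla^kp_t(v)|\lesssim w^{-k}p_t(v),\quad k=1,2 .
\end{equation}
The first bound is the theorem of Chen and Kumagai \cite{CK}; see also \cite[Section 2]{CZ}. The second is classical when $j$ is a multiple of $|h|^{-3-2s}$. It follows in general, as in \cite{CZ}, because $p_t$ is the convolution of such a stable kernel with a probability measure.

\subsection{Main estimates}
Fix a smooth function $0\le\chi\le1$, supported in $B_2$, with $\chi=1$ on $B_1$. Fix also $A\ge1$, and set
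\[
\beta=\min\{s,\nu\},\qquad a=\beta/40 .
\]
For an exponent $q\ge6$, to be chosen, and for $0<t\le1$, let
\begin{equation}\label{barrier}
W(v)=\ang v^{-q},\qquad G(t,v)=A(1+t^a)\,\chi(v)\,p_t(v)+t^{1/2}W(v).
\end{equation}
We call a nonnegative Schwartz function $f(v)$ \emph{trapped at time $t$} if
\begin{equation}\label{trap}
H-t^{1/2}W\le f\le H+G(t,\cdot)\qquad\text{on }\R^3 .
\end{equation}
The first estimate concerns large velocities, and it determines $q$.

\begin{lemma}\label{outer}
There are $q\ge6$, $R\ge20$ and $\tau_1\in(0,1]$ such that, if $t\le\tau_1$ and $f$ is trapped at time $t$, then $\int_{B_2}f\,dv\ge m/2$ and
\[
\Q(f,H+G)(v)\le0\qquad\text{for }|v|\ge R .
\]
\end{lemma}

The second says that $\chi p_t$ is an approximate solution at bounded velocities. The two terms in the first difference below are each $O(D^{-3-2s})$, so the content of the lemma is the gain of $D^\beta$.

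\begin{lemma}\label{inner}
Let $q$ and $R$ be as in Lemma \ref{outer}. If $t\le1$, $f$ is trapped at time $t$, and $|v|\le R$, then
\begin{align}
\big|\Q(f,\chi p_t)-\chi\,\partial_tp_t\big|+\big|\Q(f,H+t^{1/2}W)\big|&\lesssim D^{\beta-3-2s},\label{inner1}\\
|\mathcal L_fH|+|\mathcal L_fW|&\lesssim1 .\label{inner2}
\end{align}
\end{lemma}

These lemmas control the solution for a time which does not depend on how concentrated the datum is.

\begin{theorem}[The initial layer]\label{layer}
There is $\tau\in(0,\tau_1]$, depending only on the kernel, $H$ and $A$, with the following property. Let $0<t_0<\tau$, and let $f$ be a smooth solution on $[t_0,T)$ of any period. Suppose that \eqref{trap} holds strictly for all $x$ at time $t_0$. Then it holds for all $x$ and all $t\in[t_0,\tau]$ with $t<T$.
\end{theorem}

\subsection{Outline, and overview of the proof}
When the period is small, a bound on $\nabla_xf$ forces the mass, energy and entropy densities to be close to their spatial averages. The averages are controlled by the conservation laws and the $H$-theorem. By \cite{IS}, the densities in turn control $\nabla_xf$. This argument propagates regularity forever, provided that it can be started with constants independent of $\lambda$.

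It cannot be started from \eqref{scaleddatum}, whose entropy density is of order $\log\lambda$. We must first follow the concentrated part while its width grows from $\lambda^{-1}$ to order one. A barrier that lost a fixed factor at each doubling of the width would bound the density only by a power of $\lambda$. We therefore use the exact heat kernel $p_t$. The errors are then summable over the scales, and the bounded factor $1+t^a$ pays for them.

Section \ref{sec:size} contains a size estimate for $\mathcal L_f$. Lemmas \ref{outer} and \ref{inner} are proved in Section \ref{sec:barrier}; they involve only the velocity variable. Section \ref{sec:global} contains the space-time arguments.

\section{Size estimates for the singular integral}\label{sec:size}

\begin{proposition}\label{size}
Fix $v\in\R^3$ and $\eta>0$. Let $K(h)$ be an even kernel such that
\[
\int_{|h|=\ell}dS\,|K|\le\Lambda\,\ell^{-1-2s}\qquad\text{for all }\ell>0,
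\]
and such that $|K(h)|\le\Pi\,|h|^{-3-2s}$ whenever $|h|>\eta$ and $|v+h|<|v|/2$. Then
\begin{align*}
\int_{\R^3}dh\,|\delta_hg(v)|\,|K(h)|\lesssim{}&\Lambda\Big(\eta^{2-2s}\sup_{|u-v|\le\eta}|\nabla^2g(u)|+\eta^{-2s}\sup_{|u|\ge|v|/2}|g(u)|\Big)\\
&+\Pi\,(\eta+|v|)^{-3-2s}\,\|g\|_{L^1(B_{|v|/2})} .
\end{align*}
If $\eta\ge3|v|/2$, one may take $\Pi=0$.
\end{proposition}

\begin{proof}
For $|h|\le\eta$ use Taylor's formula. Since $K$ is even, the remaining integral is at most $2\int_{|h|>\eta}dh\,(|g(v+h)|+|g(v)|)|K|$. The term with $g(v)$, and the region $|v+h|\ge|v|/2$, give the second supremum. Where $|v+h|<|v|/2$ we have
\[
\max\{\eta,|v|/2\}<|h|<3|v|/2 ,
\]
which gives the last term and the final assertion.
\end{proof}

\begin{proposition}\label{constants}
For $K=K_f(v,\cdot)$ one may take
\begin{equation}\label{Lambda}
\Lambda\lesssim\int_{\R^3}du\,|f(u)|\,|u-v|^\nu .
\end{equation}
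If $\varphi$ is nonincreasing on $(0,\infty)$ and $|f(u)|\le\varphi(|u|)$ for $|u|\ge|v|/2$, one may take
\begin{equation}\label{Pi}
\Pi\lesssim\int_{|v|/2}^\infty d\ell\,\varphi(\ell/3)\,\ell^{\nu+2}.
\end{equation}
\end{proposition}

\begin{proof}
The first bound follows from \eqref{kernel} and the identity
\[
\int_{\mathbb S^2}de\int_{z\perp e}dz\,\phi(z)=2\pi\int_{\R^3}dz\,\frac{\phi(z)}{|z|}.
\]
For the second, suppose $|v+h|<|v|/2$. Then
\[
-2v\cdot h>\tfrac34|v|^2+|h|^2\ge\sqrt3\,|v||h| .
\]
Hence every $z\perp h$ satisfies $|v+z|\ge\frac{\sqrt3}2|v|$, and so $|z|\le|v+z|+|v|\le3|v+z|$. In \eqref{kernel} we also have $|z|\ge|h|\ge|v|/2$. Polar coordinates in the plane give \eqref{Pi}.
\end{proof}

\section{The barrier inequalities}\label{sec:barrier}

\subsection{Large velocities}

\begin{proof}[Proof of Lemma \ref{outer}]
The lower bound in \eqref{trap} gives $\int_{B_2}f\ge m/2$ for small $t$. Write
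\[
f^{\rm in}=f\ind_{B_2},\qquad f^{\rm out}=f-f^{\rm in},\qquad H+G=g+t^{1/2}W .
\]
Then $0\le f^{\rm out}\le t^{1/2}W$, while $g\ge0$ is supported in $B_2$ and $\int g\le m+2A$. We estimate three contributions for $|v|\ge20$, and in this proof we display all dependence on $q$.

\emph{The term $\Q(f,g)$.} Since $g$ vanishes near $v$, this term equals $\int dh\,g(v+h)K_f(v,h)$. Suppose $|v+h|\le2$, $z\perp h$ and $|z|\ge|h|$. Then $|z|\ge8$ and $v\cdot z=(v+h)\cdot z\ge-2|z|$, so
\[
|v+z|^2\ge|v|^2+|z|^2/2 .
\]
In particular only $f^{\rm out}$ enters $K_f(v,h)$. The substitution $z=\ang vy$ in \eqref{kernel} gives
\begin{equation}\label{o1}
\Q(f,g)(v)\le C_1\varepsilon_q\,(m+2A)\,t^{1/2}\ang v^\gamma W(v),
\end{equation}
where $C_1$ is independent of $q$ and
\[
\varepsilon_q=\int_{\R^2}dy\,(1+|y|^2/2)^{-q/2}|y|^{\nu+1}.
\]
By dominated convergence, $\varepsilon_q\to0$ as $q\to\infty$.

\emph{The term $\Q(f^{\rm in},W)$.} We use the form \eqref{dual} of $\mathcal L_f$. Let $u\in B_2$, $z=u-v$, and $y\perp z$ with $|y|\le1$. Then $v\cdot y=u\cdot y$, so
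\[
\ang{v\pm|z|y}^2=\ang v^2+|z|^2|y|^2\pm2|z|\,u\cdot y .
\]
Since $|z|/\ang v=1+O(1/|v|)$, Taylor's formula yields
\[
\frac{\delta_{|z|y}W(v)}{2W(v)}=(1+|y|^2)^{-q/2}-1+O_q\big(|y|^2/|v|\big).
\]
Therefore
\[
\Q(f^{\rm in},W)(v)=W(v)\int_{B_2}du\,f(u)\,|u-v|^\gamma\,\big[c_0-\kappa_q+O_q(1/|v|)\big],
\]
where
\[
\kappa_q=\int_{y\in\R^2,\,|y|\le1}dy\,\frac{1-(1+|y|^2)^{-q/2}}{|y|^{2+2s}}\,\omega(|y|).
\]
Because $|y|^{-2-2s}$ is not integrable, $\kappa_q\to\infty$ as $q\to\infty$. We now fix $q\ge6$ so that
\[
\kappa_q\ge c_0+2,\qquad C_1\varepsilon_q(m+2A)\le m/4 .
\]
We then fix $R\ge20$ so large that
\begin{equation}\label{o2}
\Q(f^{\rm in},W)(v)\le-\tfrac m2\ang v^\gamma W(v),\qquad|v|\ge R .
\end{equation}

\emph{The term $\Q(f^{\rm out},W)$.} Since $q>\nu+3$, Proposition \ref{constants} gives
\[
\Lambda\le C_qt^{1/2}\ang v^\nu,\qquad\Pi\le C_qt^{1/2}\ang v^{\nu+3-q}.
\]
Also $W*|\cdot|^\gamma\le C_q\ang v^\gamma$. Proposition \ref{size} with $\eta=|v|/2$ shows that
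\begin{equation}\label{o3}
|\Q(f^{\rm out},W)(v)|\le C_q\,t^{1/2}\ang v^\gamma W(v).
\end{equation}

Together, \eqref{o1}, \eqref{o2} and \eqref{o3} give
\[
\Q(f,H+G)(v)\le t^{1/2}\ang v^\gamma W(v)\Big(\frac m4-\frac m2+C_qt^{1/2}\Big),\qquad|v|\ge R .
\]
The right side is negative for $t\le\tau_1$ if $\tau_1$ is small.
\end{proof}

\subsection{Bounded velocities}

\begin{proof}[Proof of Lemma \ref{inner}]
Here $w\le1$ and $D\le1+R$. Thus a larger power of $D$ is bounded by a constant times a smaller one. Put $f=H+f_1$. By \eqref{trap},
\begin{equation}\label{remainder}
|f_1|\le2A\chi p_t+t^{1/2}W,\qquad t^{1/2}=w^s\le w^\beta .
\end{equation}

\emph{Step 1: the coefficients.} Since $\beta\le\nu$ and $\beta<2s$, \eqref{heat} gives
\[
\int_{B_2}du\,p_t(u)|u|^\nu\lesssim\int_{\R^3}du\,p_t(u)|u|^\beta\lesssim w^\beta .
\]
It follows that
\begin{equation}\label{i1}
\int_{\R^3}du\,|f_1(u)|\,|u-v|^\nu\lesssim|v|^\nu+w^\beta\lesssim D^\beta .
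\end{equation}
Next suppose $|v|\ge2w/3$. Apply \eqref{Pi} to $f_1$, with
\[
\varphi(\ell)=Ct\,\ell^{-3-2s}\ind_{\ell\le2}+t^{1/2}\ang\ell^{-q}.
\]
Using $\ell^\nu\lesssim\ell^\beta$ for $\ell\le6$, we obtain
\begin{equation}\label{i2}
\Pi\lesssim t\int_{|v|/2}^\infty d\ell\,\ell^{\beta-1-2s}+t^{1/2}\lesssim t\,|v|^{\beta-2s}+w^\beta\lesssim D^\beta .
\end{equation}
Finally,
\begin{equation}\label{i3}
f*|\cdot|^\gamma(v)\lesssim1+D^\gamma .
\end{equation}
This is clear for $\gamma\ge0$. For $\gamma<0$, only $p_t*|\cdot|^\gamma$ needs comment. If $|u-v|\le D/2$, then $w+|u|\ge D/2$, so $p_t(u)\lesssim D^{-3}$. This region contributes $O(D^\gamma)$, as $\gamma>-3$. Its complement does too, because $p_t$ has mass one.

\emph{Step 2: the smooth parts of the barrier.} By \eqref{Lambda} and \eqref{i1}, the kernel $K_f(v,\cdot)$ has $\Lambda\lesssim1$. Proposition \ref{size} with $\eta=2R$ and $\Pi=0$ proves \eqref{inner2}. With \eqref{i3} and $\gamma>-2s$, it follows that
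\[
|\Q(f,H+t^{1/2}W)|\lesssim1+D^\gamma\lesssim D^{\beta-3-2s}.
\]

\emph{Step 3: the action of $f_1$ on the peak.} Let $g$ be either $p_t$ or $\chi p_t$. If $|u-v|\le w$ or $|u|\ge|v|/2$, then $w+|u|\ge D/2$. For such $u$, \eqref{heat} gives
\[
|g(u)|+w^2|\nabla^2g(u)|\lesssim t\,D^{-3-2s}.
\]
Since $t=w^{2s}$ and $\|g\|_{L^1}\le1$, Proposition \ref{size} with $\eta=w$ becomes
\begin{equation}\label{i4}
\int_{\R^3}dh\,|\delta_hg(v)|\,|K(h)|\lesssim(\Lambda+\Pi)\,D^{-3-2s},
\end{equation}
with $\Pi=0$ allowed if $|v|\le2w/3$. Take $K=K_{f_1}(v,\cdot)$ and use \eqref{i1} and \eqref{i2}. The result is
\begin{equation}\label{i5}
|\mathcal L_{f_1}(\chi p_t)|\lesssim D^{\beta-3-2s}.
\end{equation}
Moreover, \eqref{i3} and $t\le D^{2s}$ give
\begin{equation}\label{i6}
(f*|\cdot|^\gamma)\,\chi p_t\lesssim(D^{2s}+D^\nu)\,D^{-3-2s}\lesssim D^{\beta-3-2s}.
\end{equation}

\emph{Step 4: freezing the kernel of $H$.} In \eqref{kernel} the variable $v$ occurs only in the argument of the distribution. As $H$ is Lipschitz and compactly supported,
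\[
|K_H(v,h)-j(h)|\lesssim\big(|v|+\ind_{|h|>h_0}\big)\,|h|^{-3-2s},\qquad|v|\le R .
\]
We apply \eqref{i4} with $K=|h|^{-3-2s}$ to the first part, and use $\int p_t=1$ for the second. This gives
\begin{equation}\label{i7}
|(\mathcal L_H-\mathcal J)(\chi p_t)|\lesssim|v|\,D^{-3-2s}+1+p_t(v)\lesssim D^{\beta-3-2s}.
\end{equation}
It remains to commute $\mathcal J$ with the cut-off. We claim that
\begin{equation}\label{i8}
|\mathcal J(\chi p_t)-\chi\,\mathcal Jp_t|\lesssim1 .
\end{equation}
If $|v|\ge1/2$, each term is bounded by \eqref{i4}. If $|v|<1/2$, the difference equals $\int dh\,[(\chi-1)p_t](v+h)\,j(h)$. Only $|h|\ge1/2$ contributes, and there $j$ is bounded.

Since $\partial_tp_t=\mathcal Jp_t$, the bounds \eqref{i5}--\eqref{i8} control the first term of \eqref{inner1}. The second was bounded in Step 2.
\end{proof}

\section{Space-time estimates and global existence}\label{sec:global}

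\subsection{Local existence and conditional regularity}
We use two results from the literature, both under \eqref{angular} and \eqref{range}.

\begin{proposition}[Local theory]\label{local}
Let $f_0\in\Sch$ be nonnegative, with $\inf_x\int f_0\,dv>0$. Then there is a smooth solution with datum $f_0$ on some interval $[0,T]$, $T>0$. Any two smooth solutions with this datum agree near $t=0$.
\end{proposition}

For $\gamma\ge0$, this follows from the well-posedness and the propagation of regularity in polynomially weighted Sobolev spaces proved by He and Jiang \cite{HJ}. For $\gamma<0$, well-posedness in such spaces is due to Henderson, Snelson and Tarfulea \cite{HST1}. Smoothness and rapid decay on an interval independent of the order are given by \cite[Theorems 1.1 and 1.4]{HST2}. The scaling \eqref{scaling} transfers these statements to any period.

We say that $\mathcal H(m_0,M)$ holds on a time interval if, for all $t$ in that interval and all $x$,
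\[
m_0\le\int f\,dv\le M,\qquad\int|v|^2f\,dv\le M,\qquad\int f\log f\,dv\le M .
\]

\begin{proposition}[{Imbert and Silvestre \cite[Theorem 1.2 and Section 1.1.1]{IS}}]\label{cond}
Let $f$ be a smooth solution on $[t_1,T)$ satisfying $\mathcal H(m_0,M)$, where $m_0>0$. For every $\epsilon>0$, $r\ge0$ and multi-index $\alpha$,
\[
\ang v^r|\partial^\alpha_{t,x,v}f|\le C\qquad\text{for }t_1+\epsilon\le t<T .
\]
The constant depends only on the kernel and on $\epsilon,r,\alpha,m_0,M$, and, when $\gamma\le0$, on bounds for $\sup_{x,v}\ang v^kf(t_1)$, $k\ge0$. It depends neither on $T$ nor on the period. If $T=\infty$, then $f$ converges to its Maxwellian in $L^1$ faster than any power of $1/t$.
\end{proposition}

The last assertion rests on the theorem of Desvillettes and Villani \cite{DV}. In \cite{IS} the angular kernel is positive on the whole sphere. To match this, subtract a small constant from $b$ for $\theta\le\pi/2$ and add it for $\theta>\pi/2$; this does not change $\Q(f,f)$.

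The two propositions imply a continuation principle. Suppose that $\mathcal H(m_0,M)$ holds on $[t_1,T)$ with $T<\infty$. Then $f(t)$ has a limit in $\Sch$ as $t\to T$, whose density is at least $m_0$. Hence the smooth solution extends beyond $T$.

Smooth solutions conserve the spatial averages of mass, momentum and energy, and the average of $\int f\log f\,dv$ does not increase. The last fact needs no lower bound on $f$. Indeed, $f+\epsilon e^{-|v|^2}$ solves the equation up to an error of size $O(\epsilon)$ in $L^1(\ang v^2dv)$. Its logarithm is $O(|\log\epsilon|+|v|^2)$. We may therefore perform the usual computation on this function and let $\epsilon\to0$.

\subsection{Control of the initial layer}

\begin{proof}[Proof of Theorem \ref{layer}]
We first show that, for small $\tau$, every function $f$ trapped at a time $t\le\tau$ satisfies
\begin{equation}\label{super}
\partial_tG>\Q(f,H+G)\qquad\text{on }\R^3 .
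\end{equation}
For $|v|\ge R$ this follows from Lemma \ref{outer}, since there $\partial_tG=\frac12t^{-1/2}W>0$. For $|v|\le R$, Lemma \ref{inner} gives
\begin{equation}\label{slack}
\partial_tG-\Q(f,H+G)\ge Aa\,t^{a-1}\chi p_t+\tfrac12\ang R^{-q}t^{-1/2}-CD^{\beta-3-2s}.
\end{equation}
There are two cases.
\begin{itemize}
\item If $D\ge t^{1/20}$, then $D^{\beta-3-2s}\lesssim D^{-5}\le t^{-1/4}$. For small $t$ the second term of \eqref{slack} exceeds the third.
\item If $D\le t^{1/20}$, then $\chi=1$. By \eqref{heat}, the first term is at least $c\,t^aD^{-3-2s}$. The third is at most $Ct^{\beta/20}D^{-3-2s}=Ct^{2a}D^{-3-2s}$, which is smaller for small $t$.
\end{itemize}
This proves \eqref{super}. By \eqref{inner2}, we may decrease $\tau$ so that also
\begin{equation}\label{sub}
\mathcal L_f(H-t^{1/2}W)>-\tfrac12t^{-1/2}W\qquad\text{on }B_1 .
\end{equation}

Now let $f$ be the solution. On a compact time interval, both inequalities in \eqref{trap} are strict for large $|v|$, because $f$ decays rapidly and $t\ge t_0>0$. So if strict inequality fails by time $\tau$, there is a first time $t>t_0$ and a point $(x,v)$ at which equality occurs. At that time $f(t,x,\cdot)$ is trapped. Since the barriers do not depend on $x$, we have $\nabla_xf=0$ at the point, and hence $\partial_tf=\Q(f,f)$ there.

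If the upper barrier is touched, then \eqref{touch} gives
\[
\partial_tG\le\partial_tf=\Q(f,f)\le\Q(f,H+G),
\]
contrary to \eqref{super}. If the lower barrier is touched, then $f\ge0$ forces $H(v)>0$, so $v\in B_1$. The second term of \eqref{split} is nonnegative, and therefore
\[
-\tfrac12t^{-1/2}W\ge\partial_tf\ge\mathcal L_ff\ge\mathcal L_f(H-t^{1/2}W),
\]
contrary to \eqref{sub}.
\end{proof}

We apply this to the datum \eqref{scaleddatum}. At $t_0=\lambda^{-2s}$ we have $w=\lambda^{-1}$, and \eqref{heat} gives $p_{t_0}(v)\ge c_1\lambda^3\ang{\lambda v}^{-5}$. Choose
\[
A=1+N_5/c_1 .
\]
This fixes $q$, $R$ and $\tau$. For all $v$ we have $\lambda^3F_0(x/L,\lambda v)\le Ap_{t_0}(v)$. For $|v|\ge1$ and large $\lambda$,
\[
\lambda^3F_0(x/L,\lambda v)\le2^{q/2}N_q\lambda^{3-q}W(v)<\lambda^{-s}W(v)=t_0^{1/2}W(v).
\]
Also $f(t_0)\ge H$. Hence there is $\lambda_1\ge1$ such that, for $\lambda\ge\lambda_1$, we have $t_0<\tau/2$ and \eqref{trap} holds strictly at $t_0$.

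Let $[t_0,T^*)$ be the maximal interval on which the smooth solution exists and has positive density. By Theorem \ref{layer}, it is trapped up to time $\min\{\tau,T^*\}$. On this interval $\mathcal H(m/2,M)$ holds for some $M$, which may depend on $t_0$. The continuation principle shows that
\[
T^*>\tau .
\]

When $\gamma\le0$ we also need uniform decay of every order. The next argument is a variant of the propagation estimates of \cite{IMS,HST2}.

\begin{lemma}\label{decay}
Let $\gamma\le0$. For each $r\ge6$ there is $C_r$, independent of $\lambda\ge\lambda_1$, such that $f\le C_r\ang v^{-r}$ for $t_0\le t\le\tau$ and $|v|\ge2$.
\end{lemma}

\begin{proof}
Let $\Phi=Ne^{\mu t}\ang v^{-r}$, where $N=2^rN_r+9^r$ and $\mu>0$ will be chosen. At time $t_0$ we have $f<\Phi$ for $|v|\ge2$. By \eqref{trap}, $f\le1<\Phi$ for $2\le|v|\le8$ throughout $[t_0,\tau]$.

Suppose that $f$ first touches $\Phi$ in $\{|v|\ge2\}$ at $(t,x,v)$, so that $|v|>8$. Let $g$ equal $f(t,x,\cdot)$ on $B_{|v|/2}$ and $\Phi(t,\cdot)$ elsewhere. Then $f\le g$, with equality at $v$. The bound \eqref{trap} gives
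\[
\int f\,du\lesssim1,\qquad f*|\cdot|^\gamma(v)\lesssim1,\qquad\Lambda\lesssim|v|^\nu ,
\]
and \eqref{Pi} gives $\Pi\lesssim|v|^{\nu+3}\Phi(t,v)$. We use \eqref{touch}, and Proposition \ref{size} with $\eta=|v|/4$, to find
\[
\mu\Phi\le\partial_tf\le\Q(f,g)\le C(1+|v|^\gamma)\Phi\le2C\Phi .
\]
Here $C$ depends on $r$ but not on $\mu$ or $\lambda$. The choice $\mu=2C+1$ excludes the contact.
\end{proof}

\subsection{Global existence}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda\ge\lambda_1$. On $[\tau/2,\tau]$ the upper barrier is at most $C\ang v^{-6}$. Hence $\mathcal H(m/2,M)$ holds there for some $M\ge1$ that is \emph{independent of $\lambda$}. If $\gamma\le0$, then \eqref{trap} and Lemma \ref{decay} bound each of the numbers $\sup\ang v^rf(\tau/2)$, again independently of $\lambda$.

Let $T_1$ be the supremum of the times $T\le T^*$ for which $\mathcal H(m/4,2M)$ holds on $[\tau/2,T)$. By continuity, $T_1>\tau$. Proposition \ref{cond}, with $t_1=\epsilon=\tau/2$, gives
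\[
f+|\nabla_xf|\le C_*\ang v^{-8},\qquad\tau\le t<T_1,
\]
where $C_*$ is independent of $\lambda$ and $T_1$. Since the period is $L$, for all $x$ and $y$ we have
\[
|f(t,x,v)-f(t,y,v)|\le\sqrt3\,C_*L\,\ang v^{-8}.
\]
The function $\xi\log\xi$ is H\"older continuous of order $1/2$ on $[0,C_*]$, and $\ang v^{-4}$ is integrable. Thus the mass, energy and entropy densities differ from their spatial averages by at most $CL^{1/2}$, where $C$ depends only on $C_*$.

For $t\ge\tau$, the averages of mass and energy keep their values at time $\tau$, and the average of entropy does not exceed its value at time $\tau$. Choose $\lambda_0\ge\lambda_1$ so that
\[
CL^{1/2}=C\lambda^{(\gamma-1)/2}\le\min\{m/6,\,M/2\}\qquad\text{for }\lambda\ge\lambda_0 .
\]
This is possible because $\gamma<1$. For these $\lambda$, the stronger bounds $\mathcal H(m/3,3M/2)$ hold on $[\tau/2,T_1)$.

Suppose that $T_1$ is finite. The continuation principle then gives $T^*>T_1$. By continuity, $\mathcal H(m/4,2M)$ persists beyond $T_1$, which contradicts the definition of $T_1$. Hence $T_1=T^*=\infty$.

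Proposition \ref{cond} now gives uniform bounds in $\Sch$ and convergence in $L^1$. Interpolation gives convergence in $\Sch$, faster than any power of $1/t$. The density is positive at every time, so the local uniqueness in Proposition \ref{local} implies global uniqueness. Undoing \eqref{scaling} produces the solution $F$. At each step $F_0$ entered the constants only through the numbers $N_r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
Apply Theorem \ref{main} with $H/n$ in place of $H$, and let $\lambda_n\ge1$ be admissible. Then $F_n=F_0+n^{-1}\lambda_n^{-3}H(v/\lambda_n)$ belongs to $\mathcal G$. For $0\le k\le3-3/p$,
\[
\big\|\ang v^k\partial^\alpha_{x,v}(F_n-F_0)\big\|_{L^p}\le\frac{C_\alpha}n\,\lambda_n^{k-3+3/p}\le\frac{C_\alpha}n .
\]
Finally, the nonnegative functions in $\Sch$ are dense in the nonnegative cone of $L^1$.
\end{proof}

\section*{Appendix: two forms of Carleman's representation}

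Following \cite{S}, write
\[
\Q(f,g)=\iint dv_*\,d\sigma\,B\,f(v_*')\,[g(v')-g(v)]+g(v)\iint dv_*\,d\sigma\,B\,[f(v_*')-f(v_*)].
\]
By the cancellation lemma of Alexandre, Desvillettes, Villani and Wennberg \cite{ADVW}, the last integral is $c_0\,f*|\cdot|^\gamma$, where
\[
c_0=2\pi\int_0^{\pi/2}d\theta\,\sin\theta\;b(\cos\theta)\big[\cos^{-3-\gamma}(\theta/2)-1\big]\in(0,\infty).
\]
In the first integral put $v'=v+h$ and $v_*'=v+z$. Then $z\perp h$, and
\[
|v-v_*|^2=|h|^2+|z|^2,\qquad\tan(\theta/2)=|h|/|z| .
\]
Carleman's change of variables \cite[Appendix]{GS0} replaces $dv_*\,d\sigma$ by $4|h|^{-1}|v-v_*|^{-1}dz\,dh$. This gives \eqref{split} and \eqref{kernel}, with
\[
\omega(\xi)=4\,\xi^{2+2s}(1+\xi^2)^{(\gamma-1)/2}\,b\Big(\frac{1-\xi^2}{1+\xi^2}\Big),\qquad0<\xi\le1 .
\]
By \eqref{angular}, $\omega\approx1$.

For the second form, exchange the integrations by means of
\[
\int_{\R^3}dh\int_{z\perp h}dz\,\phi(h,z)=\int_{\R^3}dz\int_{h\perp z}dh\,\frac{|h|}{|z|}\,\phi(h,z).
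\]
Both sides equal $\iint dh\,dz\,\phi\,|h|\,\delta(h\cdot z)$, where $\delta$ is the Dirac mass. Setting $h=|z|y$, we obtain
\begin{equation}\label{dual}
\mathcal L_fg(v)=\frac12\int_{\R^3}dz\,f(v+z)\,|z|^\gamma\int_{y\perp z,\ |y|\le1}dy\,\frac{\delta_{|z|y}g(v)}{|y|^{2+2s}}\,\omega(|y|).
\end{equation}

\end{document}
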